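# Arbitrarily long runs of consecutive integers with the same number of divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k$ there are infinitely many $n$ with $d(n+1)=\dots=d(n+k)$. This settles a conjecture going back to Erdős and Mirsky, whose case $k=2$ is a theorem of Heath-Brown. The number of such $n\le x$ is at least $x/(\log\log x)^{C_k}$. More generally, $(d(n+1),\dots,d(n+k))$ takes every sufficiently divisible value infinitely often, and $(\omega(n+1),\dots,\omega(n+k))$ takes every value with sufficiently large entries infinitely often. Every pattern of $\omega$ modulo $q$, of any length, occurs with positive lower density. The proofs combine an arithmetic Kakeya set, a random choice of congruence conditions, and the fundamental lemma of the sieve.

## 1. Introduction

Let $d(n)$ be the number of divisors of $n$. Let $\omega(n)$ and $\Omega(n)$ count its prime factors without and with multiplicity. Let $F(x)$ be the length of the longest run of consecutive integers up to $x$ on which $d$ is constant.

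Erdős and Mirsky [5] raised the problem of estimating $F(x)$ in 1952, and wrote that it "seems to be one of exceptional difficulty". The basic conjecture is that arbitrarily long runs exist; see [18].

### Previous results

Much is known about two consecutive integers.

- Building on work of Spiro, Heath-Brown [10] proved that $d(n)=d(n+1)$ infinitely often. Hildebrand [11] obtained $\gg x/(\log\log x)^3$ solutions up to $x$. Schlage-Puchta [16] proved that $\omega(n)=\omega(n+1)$ infinitely often.
- Goldston, Graham, Pintz and Yıldırım [7] prescribed the common value. It can be any multiple of $24$ for $d$, and any integer $\ge3$ for $\omega$. Eberhard [4] showed that $d(n+1)/d(n)$ takes every positive rational value infinitely often.
- Tao and Teräväinen [20] counted the solutions of these equations asymptotically at almost all scales, and Andreevski [1] extended this to a joint local limit theorem for $\omega$ and $\Omega$. These results rest on two-point correlations of multiplicative functions, for which see also [15].

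Much less is known for $k\ge3$ integers. Goudout [8], extending Halász's concentration theorem and earlier work by himself and by Tenenbaum, shows that
$$\sup_{m_1,\dots,m_k}\#\{n\le x:\ \omega(n+i)=m_i\ (1\le i\le k)\}\asymp_k \frac{x}{(\log\log x)^{k/2}}. \tag{1}$$
The lower bound does not identify any tuple that is attained. Tao and Teräväinen [19] showed that $(\omega(n+1),\omega(n+2),\omega(n+3))$ takes all 27 values modulo $3$ with positive lower density. Individual runs have been found by computer [13], and Spătaru [18] proved $\log F(x)\ll(\log x\log\log x)^{1/3}$.

To my knowledge it was not known that $F(x)\to\infty$, nor that $d$ or $\omega$ takes three equal consecutive values infinitely often.

### New results

**Theorem 1.** *For every $k\ge2$ there is $C_k$ such that, for all large $x$, at least $x/(\log\log x)^{C_k}$ integers $n\le x$ satisfy both*
$$d(n+1)=\dots=d(n+k)\qquad\text{and}\qquad\omega(n+1)=\dots=\omega(n+k).$$
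*Moreover, for large $x$,*
$$F(x)\gg\frac{\log\log x}{(\log\log\log x)^2}.$$

The values can also be prescribed, independently of one another, along any system of linear forms.

**Theorem 2.** *Let $\psi_i(n)=\alpha_in+\beta_i$ $(1\le i\le k)$ be pairwise non-proportional, with integer coefficients and $\alpha_i>0$. There are positive integers $M$ and $C$ with the following properties.*

*(a) If $m_1,\dots,m_k$ are positive multiples of $M$, then infinitely many $n$ satisfy $d(\psi_i(n))=m_i$ for all $i$.*

*(b) If $m_1,\dots,m_k\ge M$ are integers, then infinitely many $n$ satisfy $\omega(\psi_i(n))=m_i$ for all $i$.*

*(c) For fixed $A>0$ and large $x$, uniformly for integers $m_i$ with $|m_i-\log\log x|\le A\sqrt{\log\log x}$,*
$$\#\{n\le x:\ \omega(\psi_i(n))=m_i\ (1\le i\le k)\}\gg\frac{x}{(\log\log x)^C}.$$

By (a), the numbers $d(n+1),\dots,d(n+k)$ are infinitely often in any prescribed positive rational proportions. Part (c) complements (1) with a lower bound at every point of the central range.

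For functions with finitely many values we obtain positive density. A function $f$ from $\mathbb N$ to an abelian group is *additive* if $f(ab)=f(a)+f(b)$ whenever $(a,b)=1$.

**Theorem 3.** *Let $G$ be a finite abelian group, let $f:\mathbb N\to G$ be additive, and let $k\ge2$. Let $\mathcal B$ be a possibly empty set of primes greater than $k$ with $\sum_{p\in\mathcal B}1/p<\infty$. Suppose that $G$ is generated by the elements that equal $2f(p)-f(p^2)$ for infinitely many primes $p\notin\mathcal B$.*

*Then for any $g_1,\dots,g_k\in G$ there is a set of $n$ of positive lower density on which, for all $1\le i\le k$, we have $f(n+i)=g_i$ and $n+i$ has no prime factor in $\mathcal B$.*

**Corollary 4.** *(a) For all $k,q\ge2$, the tuple $(\omega(n+1),\dots,\omega(n+k))$ takes each of the $q^k$ values modulo $q$ with positive lower density.*

*(b) Let $\tau$ be Ramanujan's function, and suppose $\tau(j)\ne0$ for $j\le k$. Then $(\tau(n+1),\dots,\tau(n+k))$ has each of the $2^k$ sign patterns with positive lower density.*

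For earlier work on two and three consecutive Hecke eigenvalues, see [14] and [12].

The exponents we obtain are far from the expected ones: in Theorem 1 we get $C_k=\exp(O(k\log^2k))$. The method also does not treat $\Omega$ or the Liouville function, because it relies on the failure of complete additivity.

### The method

Heath-Brown constructs many linear forms such that any two of them, after division by a common factor, become consecutive integers. A sieve and the pigeonhole principle then give two forms with the same number of prime factors. For $k\ge3$ one needs $k$ forms in arithmetic progression, divisible by their common difference, and the pigeonhole argument no longer applies. We replace it by three observations.

1. Using an arithmetic Kakeya set, one can find $N$ linear forms containing more than $N(\log N)^{A}$ such progressions, for any fixed $A$.
2. Since $d$ is not completely multiplicative, the effect of dividing by the common difference can be adjusted by congruences, separately for each term of each progression. Each progression can therefore be given its own *target*. It yields a run whenever the numbers of prime factors of its $k$ terms equal the target.
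3. The sieve confines most of these numbers to a range of length $O_k(\log N)$. If the targets are chosen at random, there are so many progressions that every possible outcome of the sieve hits some target.

Throughout, $p$ denotes a prime and $i$ ranges over $1,\dots,k$, where $k\ge2$.

## 2. A hypergraph with many edges

We use a construction of Green and Ruzsa [9, §5]. Let $Q$ be the product of the first $\nu$ odd primes, and let $E=\{0,1,\dots,Q-1\}$. For $e\in E$, let $a_e$ be the least nonnegative residue of $e^2$ modulo $Q$. Put
$$v(e,i)=(i,\ a_e+ie),\qquad V=\{v(e,i):e\in E,\ 1\le i\le k\},\qquad N=|V|.$$
We regard $e$ as an edge with vertices $v(e,1),\dots,v(e,k)$.

**Lemma 5.** *We have $k\le N\le k(k+1)(2/3)^\nu Q$.*

*Proof.* The lower bound is clear. Fix $i$. Modulo a prime $p\mid Q$, the number $a_e+ie\equiv(e+i/2)^2-i^2/4$ takes $(p+1)/2\le2p/3$ values. So it takes at most $(2/3)^\nu Q$ values modulo $Q$. It also lies in $[0,(k+1)Q)$, which contains $k+1$ integers of each class. ∎

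The next lemma is a first moment argument of the kind used for correspondence colouring [3].

**Lemma 6.** *Let $\Sigma$ be a set of $\sigma\ge1$ colours, and let $E'\subseteq E$ satisfy*
$$|E'|>2\sigma^kN\log(\sigma+1).$$
*Call a map $c:V\to\Sigma\sqcup\{*\}$ admissible if at least half of the edges in $E'$ have no vertex coloured $*$. There are targets $\theta_{e,i}\in\Sigma$ $(e\in E')$ such that, for every admissible $c$, some $e\in E'$ satisfies*
$$c(v(e,i))=\theta_{e,i}\quad\text{for all }i.$$

*Proof.* Choose the targets independently and uniformly. For a fixed admissible $c$, the probability that no edge has the required property is at most
$$(1-\sigma^{-k})^{|E'|/2}\le\exp\left(-\frac{|E'|}{2\sigma^k}\right)<(\sigma+1)^{-N}.$$
There are at most $(\sigma+1)^N$ maps $c$, so the union bound finishes the proof. ∎

## 3. Turning edges into consecutive integers

Suppose that $\nu$ is large enough that $N\le Q$. Fix a residue class $n_0\bmod P_0$ and put $P=P_0\cdot(2Q)!$. For a positive integer $u\equiv1\pmod P$, define
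$$q_e=u+Pe\quad(e\in E),\qquad h_v=iu+Py\quad(v=(i,y)\in V).$$

The $h_v$ are positive, and they are distinct because $h_{(i,y)}\equiv i\pmod P$ and $P>k$.

Each $q_e$ is $1$ modulo $P$, so its prime factors exceed $2Q$. A common prime factor of $q_e$ and $q_{e'}$ would thus divide $e-e'$, forcing $e=e'$. Hence the $q_e$ are pairwise coprime.

For a positive integer $X$, put $n_e=(X+Pa_e)/q_e$. The definitions give
$$q_e\,(n_e+i)=X+h_{v(e,i)}. \tag{2}$$
The Chinese remainder theorem will make every $n_e$ an integer. A similar use of it appears in [9, §4].

We also plant primes in the $q_e$. Let $\mathcal P_{e,i}$ be pairwise disjoint finite sets of primes not dividing $P$, and put
$$\Pi_e=\prod_i\prod_{p\in\mathcal P_{e,i}}p,\qquad W_1=P\prod_e\Pi_e^2.$$
We require
$$u\equiv1\pmod P,\qquad u+Pe\equiv\Pi_e\pmod{\Pi_e^2}\quad(e\in E). \tag{3}$$
These conditions define one class modulo $W_1$. They ensure that $p\,\|\,q_e$ for every $p\in\mathcal P_{e,i}$.

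For an additive function $f$ and an integer $\gamma\ge0$, define
$$\delta_p(\gamma)=f(p)+f(p^\gamma)-f(p^{\gamma+1}).$$
Note that $\delta_p(0)=0$.

**Lemma 7.** *Let $u>0$ satisfy (3). Choose an integer $\gamma_p\in[0,T]$ for each $p\in\bigcup\mathcal P_{e,i}$, and put $W_2=P\prod_eq_e^{T+2}$. There is a class modulo $W_2$ such that, for every positive $X$ in it and every $e$, the number $n_e$ is a positive integer, $n_e\equiv X\equiv n_0\pmod P$, and*
$$f(n_e+i)=f(X+h_{v(e,i)})-f(q_e)+\sum_{p\in\mathcal P_{e,i}}\delta_p(\gamma_p)\qquad(1\le i\le k). \tag{4}$$

*Proof.* For each $e$, choose an integer $\xi_e$ as follows. If $p\in\mathcal P_{e,i}$ and $\gamma_p\ge1$, require
$$\xi_e\equiv p^{\gamma_p}-i\pmod{p^{\gamma_p+1}}.$$
For every other prime $p\mid q_e$, require $\xi_e\equiv0\pmod p$. Now impose
$$X\equiv n_0\pmod P,\qquad X+Pa_e\equiv q_e\xi_e\pmod{q_e^{T+2}}\quad(e\in E).$$
The moduli are pairwise coprime, so this defines a class modulo $W_2$.

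In this class $n_e$ is an integer, with $n_e\equiv\xi_e\pmod{q_e^{T+1}}$ and $n_e\equiv X\pmod P$. Every prime $p\mid q_e$ exceeds $k$. So the exponent of such a prime in $n_e+i$ is $\gamma_p$ if $p\in\mathcal P_{e,i}$, and $0$ otherwise. Comparing prime by prime,
$$f\big(q_e(n_e+i)\big)=f(q_e)+f(n_e+i)-\sum_{p\in\mathcal P_{e,i}}\delta_p(\gamma_p).$$
Together with (2), this is (4). ∎

In (4), the only term on the right that varies with $X$ depends on the vertex alone. The final sum can be chosen separately for each pair $(e,i)$.

## 4. Patterns in finite groups

This section needs no sieve and is not used later. It is the simplest instance of the method, particularly when $\mathcal B=\varnothing$.

Call an integer *$\mathcal B$-free* if it has no prime factor in $\mathcal B$. We use the following standard fact.

(†) Take finitely many linear polynomials with positive integer coefficients. Suppose that for each $p\in\mathcal B$ there is a $t$ at which none is divisible by $p$. Then they are all $\mathcal B$-free for a set of $t$ of positive lower density.

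Indeed, by the Chinese remainder theorem and the convergence of $\sum_{\mathcal B}1/p$, the density of $t$ avoiding the primes of $\mathcal B$ up to $y$ is bounded below independently of $y$. For large $y$, the remaining primes remove a set of upper density $O(\sum_{p\in\mathcal B,\,p>y}1/p)$, which tends to $0$.

**Proof of Theorem 3.** By Lemma 5 we can choose $\nu$ so that $Q>2|G|^kN\log(|G|+1)$. In particular $N\le Q$. Let $\theta_{e,i}\in G$ be the targets given by Lemma 6 with $\Sigma=G$ and $E'=E$. Take $P_0=1$ and $n_0=0$.

For each generator $g$ in the hypothesis, put into each $\mathcal P_{e,i}$ exactly $|G|$ new primes $p\notin\mathcal B$ with $p\nmid P$ and $\delta_p(1)=g$. Then every element of $G$ has the form $\sum_{p\in\mathcal P_{e,i}}\delta_p(\gamma_p)$ with $\gamma_p\in\{0,1\}$.

Choose $u$ satisfying (3) with all $q_e$ $\mathcal B$-free. This is possible by (†). A prime of $\mathcal B$ dividing $P$ divides no $q_e$, and any other prime of $\mathcal B$ exceeds $Q$ and is coprime to $W_1$.

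Now choose the $\gamma_p$ so that
$$\sum_{p\in\mathcal P_{e,i}}\delta_p(\gamma_p)=g_i+f(q_e)-\theta_{e,i}.$$
For $X$ in the class given by Lemma 7, we have
$$f(n_e+i)=g_i+f(X+h_{v(e,i)})-\theta_{e,i}.$$
Apply Lemma 6 to the colouring $c(v)=f(X+h_v)$. For every such $X$, it gives an edge $e$ with $f(n_e+i)=g_i$ for all $i$.

By (†), all the $X+h_v$ are $\mathcal B$-free for a set of these $X$ of positive lower density. To check its hypothesis, note that if $p\in\mathcal B$ divides $P$, then $X+h_{(i,y)}\equiv i\not\equiv0\pmod p$. Any other $p\in\mathcal B$ exceeds $N$ and is coprime to $W_2$. For these $X$, all the $n_e+i$ are $\mathcal B$-free by (2).

Finally, $n_e\ll X$, and each integer arises as some $n_e$ for at most $Q$ values of $X$. So the integers obtained have positive lower density. ∎

**Proof of Corollary 4.** Part (a) follows from $2\omega(p)-\omega(p^2)=1$.

For (b), let $\mathcal B=\{p:\tau(p)=0\}$. Its elements exceed $k$. Serre [17] showed that it has $O(x/(\log x)^{1+c})$ elements up to $x$, for some $c>0$. Hence $\sum_{\mathcal B}1/p<\infty$.

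We recall Lehmer's argument that $\tau(p^a)\neq0$ for $p\notin\mathcal B$. Write $\tau(p)=2p^{11/2}\cos\vartheta$. By the Hecke recursion, $\tau(p^a)=0$ forces $\sin((a+1)\vartheta)=0\ne\sin\vartheta$. Then $\tau(p)^2/p^{11}=4\cos^2\vartheta$ is a rational algebraic integer, so it is $1$, $2$ or $3$. This requires $\tau(2)=\pm2^6$ or $\tau(3)=\pm3^6$, whereas $\tau(2)=-24$ and $\tau(3)=252$.

Define an additive $f:\mathbb N\to\mathbb Z/2\mathbb Z$ by setting $f(p^a)=1$ exactly when $\tau(p^a)<0$. For $\mathcal B$-free $n$, the sign of $\tau(n)$ is $(-1)^{f(n)}$. By the Sato–Tate theorem [2], infinitely many $p$ satisfy $0<|\tau(p)|<p^{11/2}$. For these, $\tau(p^2)=\tau(p)^2-p^{11}<0$, so $2f(p)-f(p^2)=1$. Theorem 3 now applies. ∎

## 5. A sieve lemma

We use the fundamental lemma in the following form [6, Theorem 6.9].

**Fundamental lemma.** *Let $\mathcal S$ be a set of primes less than $z$, where $z\ge2$. Suppose that a finite sequence of integers has $g(b)Y+r_b$ terms divisible by $b$, for each squarefree $b$ composed of primes of $\mathcal S$. Here $g$ is multiplicative, $0\le g(p)<1$, and for some $K>1$ and $\kappa>0$,*
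$$\prod_{p\in\mathcal S,\ w\le p<w'}(1-g(p))^{-1}\le K\left(\frac{\log w'}{\log w}\right)^\kappa\qquad(2\le w<w'\le z).$$
*Put $U=\prod_{p\in\mathcal S}(1-g(p))$ and $D=z^s$, where $s\ge9\kappa+1$. Then the number of terms with no prime factor in $\mathcal S$ differs from $YU$ by at most*
$$\exp(9\kappa-s)K^{10}\,YU+\sum_{b\le D}|r_b|.$$

In this section $N\ge2$ is arbitrary. Call a family of $N$ linear polynomials $L_v(t)$ with positive integer coefficients *$W$-regular* if:

- every prime up to $2N$ divides $W$;
- every value $L_v(t)$ is coprime to $W$;
- modulo each $p\nmid W$, each $L_v$ has exactly one root, and these $N$ roots are distinct.

Write
$$\rho_x(\ell)=\frac{(\log\log x)^\ell}{\ell!\,\log x}\le1.$$

The next lemma controls the number of prime factors of the $L_v(t)$ to within $O(\log N)$ on average. Summing over the small prime factors, as in part (b), follows an idea of Hildebrand [11].

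**Lemma 8.** *There is an absolute constant $C_0\ge1$ with the following property. Let $(L_v)$ be a $W$-regular family of $N$ polynomials with coefficients at most $H$. Let $w_v\ge0$ be weights with sum $1$. For integers $\ell_v\ge0$, let $Z(x)$ count the integers $1\le t\le x$ for which all the $L_v(t)$ are squarefree and*
$$c_v:=\omega(L_v(t))-\ell_v\ge0\ \text{ for all }v,\qquad\sum_vw_vc_v\le C_0\log N.$$

*(a) If all $\ell_v=0$ and $\log x\ge C_0(N^3+\log H)$, then $Z(x)>0$.*

*(b) For a fixed family and large $x$, we have $Z(x)\gg x\prod_v\rho_x(\ell_v)$, uniformly for $\ell_v\le3\log\log x$.*

*Proof.* We sieve by primes $p\nmid W$, with $g(p)=N/p<1/2$. Since $(1-N/p)^{-1}\le(1-1/p)^{-2N}$, Mertens' theorem allows $\kappa=2N$ and $K=\exp(O(N))$. Fix an absolute constant $C_1\ge19$ such that $s=C_1N$ gives $\exp(9\kappa-s)K^{10}\le1/2$. Put
$$D=x^{1/10},\qquad z=D^{1/s}.$$

In both parts we may assume $\log x\ge C_0(N^3+\log H)$. Then $\log z\ge C_0N^2/(10C_1)$. Also $U\ge K^{-1}(\log z/\log2)^{-2N}$ for any set of sieving primes. So for $C_0$ large,
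$$z\ge(100N)^2,\qquad U\ge z^{-1/2},\qquad L_v(t)\le x^{11/10}\quad(t\le x). \tag{5}$$

*Fixing the small prime factors.* Let $m_v$ be positive integers with $\omega(m_v)=\ell_v$. Suppose that their product $m$ is squarefree, coprime to $W$, at most $D$, and composed of primes less than $z$.

Let $\mathcal A$ be the set of $1\le t\le x$ such that $p\,\|\,L_v(t)$ for all $v$ and all $p\mid m_v$. It is defined by $\varphi(m)$ classes modulo $m^2$. We sieve the sequence $\prod_vL_v(t)$, $t\in\mathcal A$, by $\mathcal S=\{p<z:p\nmid Wm\}$. Take
$$Y=x\varphi(m)/m^2.$$
Then $Y\ge x^{4/5}$, so $YU\ge x^{3/4}$ by (5).

Counting residue classes gives $|r_b|\le\varphi(m)N^{\omega(b)}\le mb$. Hence $\sum_{b\le D}|r_b|\le x^{3/10}$. The same bound holds, with $Y/p$ in place of $Y$, on the subsequence where $p\mid L_v(t)$, for any given $v$ and any prime $p\ge z$ not dividing $W$. So the sifted set $\mathcal A'\subseteq\mathcal A$ satisfies
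$$|\mathcal A'|\ge\tfrac12YU-x^{3/10},\qquad\#\{t\in\mathcal A':p\mid L_v(t)\}\le\frac{3YU}{2p}+x^{3/10}\quad(p\ge z). \tag{6}$$
The second bound is trivial when $p\mid W$.

By regularity, a prime dividing $m_v$ divides no other $L_{v'}(t)$ when $t\in\mathcal A$. So for $t\in\mathcal A'$, the number $L_v(t)$ is $m_v$ times an integer with no prime factor below $z$.

*Removing squares.* The number of $t\in\mathcal A$ with $p^2\mid L_v(t)$ for some $v$ and some $p\ge z$ is at most
$$N\sum_{z\le p\le x^{11/20}}\left(\frac Y{p^2}+m\right)\le\frac{2NY}z+Nx^{13/20}\le\frac{YU}{10},$$
by (5). Thus the set $\mathcal A''$ of $t\in\mathcal A'$ with all $L_v(t)$ squarefree has at least $YU/3$ elements.

*Counting large prime factors.* For $t\in\mathcal A''$, the number $c_v$ counts the primes $p\ge z$ dividing $L_v(t)$. At most $10$ of them exceed $D$. By (6), the mean of $c_v$ over $\mathcal A''$ is at most
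$$10+\frac92\sum_{z\le p\le D}\frac1p+\frac{3x^{2/5}}{YU}\ll\log s\ll\log N.$$
The implied constants do not depend on $C_0$. For $C_0$ large, Markov's inequality therefore shows that at least $YU/6$ elements of $\mathcal A''$ are counted by $Z(x)$. Taking all $m_v=1$ proves (a).

*Proof of (b).* Different tuples $(m_v)$ give disjoint sets $\mathcal A''$, since $m_v$ is the part of $L_v(t)$ composed of primes below $z$. Also
$$U\ge\prod_{2N<p<z}(1-N/p)\gg_N(\log x)^{-N}.$$
Hence
$$Z(x)\gg\frac x{(\log x)^N}\sum_{(m_v)}\frac{\varphi(m)}{m^2}. \tag{7}$$

Put $y=\max(W,32N^2)$, and fix $0<\varepsilon<\min(1/(200N),1/(10s))$. Let
$$\Lambda=\sum_{y<p\le x^\varepsilon}\frac{p-1}{p^2}=\log\log x+O(1),\qquad\ell=\sum_v\ell_v\le4N\Lambda.$$
Sample $\ell$ primes independently from $(y,x^\varepsilon]$, giving $p$ probability $(p-1)/(p^2\Lambda)$.

The probability of a repetition is at most $\ell^2/(2\Lambda^2y)\le1/4$. The expected logarithm of the product is at most $5N\varepsilon\log x$ for large $x$, so the product exceeds $D$ with probability at most $1/4$.

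Split each remaining sample into consecutive blocks of lengths $\ell_v$. This gives a tuple $(m_v)$ allowed in (7), and each tuple arises from at most $\prod_v\ell_v!$ samples. Therefore
$$\sum_{(m_v)}\frac{\varphi(m)}{m^2}\ge\frac{\Lambda^\ell}{2\prod_v\ell_v!}\gg\prod_v\frac{(\log\log x)^{\ell_v}}{\ell_v!},$$
where the last step uses $\ell\ll\log\log x$. With (7), this proves (b). ∎

## 6. The main construction

Let $G$ be any abelian group. Let $f:\mathbb N\to G$ be additive, and suppose that $f(p^a)=f_a$ depends only on $a$. Then
$$\delta_p(\gamma)=\delta(\gamma):=f_1+f_\gamma-f_{\gamma+1},$$
where $f_0=0$. We assume:

**(H)** $f_1$ lies in the subgroup $\Gamma$ generated by the elements $\delta(\gamma)$, $\gamma\ge0$.

By induction, $f_a\equiv af_1\pmod\Gamma$, and so $f(n)\equiv\Omega(n)f_1\pmod\Gamma$. Thus (H) can fail only if the value $f(n)$ determines $\Omega(n)$ modulo some integer greater than $1$.

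**Theorem 9.** *Let $f$ be as above and satisfy (H). Fix $k\ge2$ and a class $n_0\bmod P_0$. There are $g\in G$ and an integer $N\le\exp(O(k\log^2k))$ such that the following holds.*

*For any fixed positive integers $b_1,\dots,b_k$ and large $x$, uniformly for integers $0\le\ell_i\le2\log\log x$, there are*
$$\gg x\prod_i\rho_x(\ell_i)^N$$
*positive integers $n\le x$ with $n\equiv n_0\pmod{P_0}$ and*
$$f(n+i)=g+f(b_i)+\ell_if_1\qquad(1\le i\le k). \tag{8}$$

*Moreover, there is a positive integer $n$, not restricted to a residue class, with $f(n+1)=\dots=f(n+k)$ and $\log\log(n+k)\ll_fk\log^2k$.*

*Proof.* **Parameters.** With $Q$ as in §2, put $r=\lceil2C_0k\log Q\rceil$. We choose $\nu$ so that
$$(3/2)^\nu>4k(k+1)(r+1)^{k+1}\log(r+2). \tag{9}$$
Chebyshev's estimates give $\log Q\ll\nu\log(2\nu)$. So the logarithm of the right side of (9) is $O(k\log(k\nu))$, and we may take $\nu\ll k\log k$. By Lemma 5,
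$$k\le N\le Q,\qquad\log Q\ll k\log^2k. \tag{10}$$

By (H) and $\delta(0)=0$, there are two lists of nonnegative integers $(\gamma'_j)$ and $(\gamma''_j)$, of the same length $J\ge1$ and depending only on $f$, such that
$$\sum_j\delta(\gamma'_j)=\eta,\qquad\sum_j\delta(\gamma''_j)=\eta-f_1$$
for some $\eta\in G$. In the setting of §3, let each $\mathcal P_{e,i}$ consist of $rJ$ primes.

**Step 1: making $f(q_e)$ constant on many edges.** Write the positive solutions of (3) as $u=u_0+W_1t$, with $1\le u_0\le W_1$. Consider the $Q$ polynomials
$$R_e(t)=\frac{q_e}{\Pi_e}=\frac{u_0+Pe+W_1t}{\Pi_e}.$$

They form a $W_1$-regular family. All primes up to $2Q$ divide $P$. The values of $R_e$ are coprime to $P\Pi_e$ by (3), and to the other $\Pi_{e'}$ because the $q_e$ are pairwise coprime. A prime $p\nmid W_1$ does not divide $P(e-e')$ for $e\ne e'$, so the roots modulo $p$ are distinct.

Lemma 8(a), with equal weights, gives a $t$ for which all $R_e(t)$ are squarefree and the mean of $\omega(R_e(t))$ is at most $C_0\log Q\le r/2$. Fix this $t$, and hence $u$.

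At least half of the edges have $\omega(R_e(t))\le r$. So $\omega(R_e(t))$ is constant on a set $E'\subseteq E$ with
$$|E'|\ge\frac Q{2(r+1)}.$$
The numbers $q_e=\Pi_eR_e(t)$ with $e\in E'$ are squarefree and have the same number of prime factors. Thus $f(q_e)$ has a common value $\zeta$ on $E'$.

**Step 2: installing the targets.** By (9) and Lemma 5,
$$|E'|>2(r+1)^kN\log(r+2).$$
Let $\theta_{e,i}$ be the targets given by Lemma 6 for $E'$ and $\Sigma=\{0,1,\dots,r\}$.

For $e\in E'$, split $\mathcal P_{e,i}$ into $r$ blocks of $J$ primes. Assign the exponents $(\gamma''_j)$ to $\theta_{e,i}$ of the blocks, and $(\gamma'_j)$ to the others. For $e\notin E'$, take all exponents to be $0$.

Lemma 7 gives a class $X_1\bmod W_2$, with $1\le X_1\le W_2$, on which
$$f(n_e+i)=f(X+h_{v(e,i)})-\zeta+r\eta-\theta_{e,i}f_1\qquad(e\in E'). \tag{11}$$

**Step 3: equalising the fixed factors.** Put
$$A_v=X_1+h_v,\qquad W_3=W_2\prod_vA_v^2\prod_{v\ne v'}|h_v-h_{v'}|,\qquad g=r\eta-\zeta+\sum_vf(A_v).$$
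None of these depends on the $b_i$, the $\ell_i$ or $x$.

Choose pairwise coprime positive integers $B_v$, coprime to $W_3$, such that
$$f(B_v)=f(b_i)+\sum_{v'\ne v}f(A_{v'})\qquad\text{for }v=(i,y). \tag{12}$$
To construct $B_v$, replace the primes in each of the numbers $b_i$ and $A_{v'}$ $(v'\ne v)$ by new primes, never using a prime twice, and multiply the results. This gives (12) because $f(p^a)$ does not depend on $p$.

Let $W=W_3\prod_vB_v^2$. Choose $1\le X_2\le W$ with
$$X_2\equiv X_1\pmod{W_3},\qquad X_2+h_v\equiv B_v\pmod{B_v^2}\quad(v\in V).$$
Now let $t$ be a new variable and put $X=X_2+Wt$. Then
$$X+h_v=A_vB_vL_v(t),$$
where $L_v$ is a linear polynomial with positive integer coefficients.

The family $(L_v)$ is $W$-regular, for the following reasons.

- Every prime up to $2N$ divides $P$, and hence $W$.
- We have $B_vL_v(t)\equiv1\pmod{W_3/A_v}$, and every prime factor of $W_3$ divides $W_3/A_v$. So $L_v(t)$ is coprime to $W_3$.
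- We have $A_vL_v(t)\equiv1\pmod{B_v}$. So $L_v(t)$ is coprime to $B_v$.
- For $v'\ne v$, a prime factor of $B_{v'}$ divides $X+h_{v'}$ but not $h_v-h_{v'}$. So it does not divide $L_v(t)$.
- Modulo $p\nmid W$, the polynomial $L_v$ has the same single root as $X_2+Wt+h_v$. These roots are distinct because $p\nmid h_v-h_{v'}$.

In particular $A_v$, $B_v$ and $L_v(t)$ are pairwise coprime. Combining (11) and (12), we obtain
$$f(n_e+i)=g+f(b_i)+f\big(L_{v(e,i)}(t)\big)-\theta_{e,i}f_1\qquad(e\in E'). \tag{13}$$

**Step 4: hitting a target.** Apply Lemma 8 to $(L_v)$. For $v=(i,y)$, take
$$\ell_v=\ell_i,\qquad w_v=\frac{\#\{e\in E':v(e,i)=v\}}{k|E'|}.$$
These weights sum to $1$. Let $t$ be any integer counted in that lemma. Then the nonnegative integers $c_v=\omega(L_v(t))-\ell_v$ satisfy
$$\frac1{|E'|}\sum_{e\in E'}\sum_ic_{v(e,i)}\le kC_0\log N\le\frac r2.$$
So at least half of the edges in $E'$ have $c_v\le r$ at all their vertices.

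Colour $v$ by $c_v$ if $c_v\le r$, and by $*$ otherwise. This colouring is admissible. By the choice of targets, some $e\in E'$ has $c_{v(e,i)}=\theta_{e,i}$ for all $i$. Since the $L_v(t)$ are squarefree,
$$f\big(L_{v(e,i)}(t)\big)=(\ell_i+\theta_{e,i})f_1.$$
By (13), the integer $n=n_e$ satisfies (8). By Lemma 7, it lies in the class $n_0\bmod P_0$.

Each $n_e$ is an increasing linear function of $t$. So there is a constant $c>0$ such that all $n_e\le x$ when $1\le t\le cx$, and each $n$ arises from at most $Q$ values of $t$. By Lemma 8(b), the number of solutions is
$$\gg x\prod_v\rho_{cx}(\ell_v)\gg x\prod_v\rho_x(\ell_v)\ge x\prod_i\rho_x(\ell_i)^N.$$

**Step 5: the size of one solution.** Take $P_0=1$, all $b_i=1$ and all $\ell_i=0$. Always choose the smallest available primes. Call a positive integer *moderate* if its logarithm is at most $Q^{O(1)}$, with constants depending only on $f$. A product of $Q^{O(1)}$ moderate integers is moderate.

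The number $P=(2Q)!$ is moderate, and there are $QkrJ=Q^{O(1)}$ planted primes. So $W_1$ is moderate. By Lemma 8(a), we can take $u$ moderate in Step 1. Then the $q_e$, the $h_v$, $W_2$, the $A_v$ and $W_3$ are moderate.

A moderate integer has $Q^{O(1)}$ prime factors, counted with multiplicity. Hence the $B_v$ together have $Q^{O(1)}$ prime factors, and these must avoid only $Q^{O(1)}$ primes. So the $B_v$, $W$ and the coefficients of the $L_v$ are moderate.

Using Lemma 8(a) in Step 4 now gives a moderate $t$, and so a moderate solution $n$. By (10),
$$\log\log(n+k)\ll_f\log Q\ll k\log^2k.$$
This completes the proof. ∎

## 7. Proofs of Theorems 1 and 2

Regard $f=(d,\omega)$ as an additive function with values in $\mathbb Q_{>0}^\times\times\mathbb Z$, where the first coordinate is written multiplicatively. Then
$$f_1=(2,1),\qquad\delta(\gamma)=\left(\frac{2(\gamma+1)}{\gamma+2},\ 1\right)\quad(\gamma\ge1).$$
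Since $\frac85\cdot\frac53\cdot\frac34=2$, we have
$$f_1=\delta(3)+\delta(4)-\delta(1).$$
So (H) holds for the pair $(d,\omega)$, and hence also for $d$ and $\omega$ separately.

By Stirling's formula, for large $x$,
$$\rho_x(\ell)\gg_A(\log\log x)^{-1/2}\qquad\text{when }|\ell-\log\log x|\le A\sqrt{\log\log x}. \tag{14}$$

**Proof of Theorem 1.** Apply Theorem 9 to $f=(d,\omega)$, with $P_0=1$, $b_i=1$ and $\ell_i=\lfloor\log\log x\rfloor$. By (14) there are $\gg_kx(\log\log x)^{-kN/2}$ solutions. So we may take $C_k=kN$.

For the bound on $F(x)$, apply the last assertion of Theorem 9 with
$$k=\left\lfloor\frac{c\log\log x}{(\log\log\log x)^2}\right\rfloor.$$
If $c>0$ is a small enough absolute constant, the resulting run lies below $x$. ∎

**Proof of Theorem 2.** After translating $n$, we may assume that all $\beta_i>0$. Put $\alpha=\prod_i\alpha_i$. Then
$$\frac{\alpha}{\alpha_i}\psi_i(n)=\alpha n+j_i,$$
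where the $j_i$ are distinct positive integers.

Restrict $n$ to multiples of $\alpha\prod_i\beta_i$. Then $\psi_i(n)/\beta_i$ is an integer congruent to $1$ modulo $\alpha$. So each prime dividing $\alpha$ has a fixed exponent in $\psi_i(n)$. It follows that $f(\alpha n+j_i)-f(\psi_i(n))$ is independent of $n$, for any additive $f$.

Let $f$ be $d$ or $\omega$. Apply Theorem 9 to the variable $\alpha n$, in the class $0\bmod\alpha^2\prod_i\beta_i$, with length $\max(2,j_1,\dots,j_k)$. Use the data $b_i,\ell_i$ at position $j_i$, and the data $1,\ell_1$ at all other positions. We obtain elements $g_i$ and a constant $C'$, depending only on $f$ and the forms, such that
$$f(\psi_i(n))=g_i+f(b_i)+\ell_if_1\qquad(1\le i\le k)$$
has $\gg x\prod_i\rho_x(\ell_i)^{C'}$ solutions $n\le x$. For fixed $\ell_i$ this tends to infinity. Taking $b_i=1$ and $\ell_i=0$ shows that each $g_i$ is a value of $f$.

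For $f=d$, the $g_i$ are therefore positive integers. If $g_i\mid m_i$, take $\ell_i=0$ and $b_i=2^{m_i/g_i-1}$. Then $d(\psi_i(n))=g_i\,d(b_i)=m_i$.

For $f=\omega$, the $g_i$ are nonnegative integers. If $m_i\ge g_i$, take $b_i=1$ and $\ell_i=m_i-g_i$. Then $\omega(\psi_i(n))=m_i$.

Choose $M$ divisible by all the $g_i$ for $d$, and larger than all the $g_i$ for $\omega$. This proves (a) and (b). Part (c) follows from the uniformity in the $\ell_i$, together with (14) applied with $A+1$ in place of $A$. ∎
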